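\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dG}{d_\Gamma}
\newcommand{\cH}{\mathcal H}
\newcommand{\np}{\nabla^\perp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Global stabilization in a 2d channel]{Global stabilization of the non-homogeneous Navier--Stokes equations in a 2d channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Poiseuille flow in a rectangular channel is globally stabilizable for the density dependent incompressible Navier--Stokes equations, at every viscosity. The control is finite dimensional and acts only on the velocity, on an arbitrarily small part of the inlet. The initial velocity may be arbitrarily large, and the initial density is any measurable function lying between two positive constants. The velocity converges at any prescribed exponential rate. The density converges in $L^p$ at the rate $t^{-1/p}$, which is optimal. This removes the two smallness assumptions and the support assumption from a theorem of S.~Mitra.
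\end{abstract}
\maketitle

\section{Introduction}
\subsection{Settings of the problem}
Fix $d,\nu>0$ and $0<L<\frac12$, and set
\[
\Omega=(0,d)\times(0,1),\quad \Gamma=\partial\Omega,\quad \Gamma_c=\{0\}\times(L,1-L),\quad Q_T=\Omega\times(0,T),\quad \Sigma_T=\Gamma\times(0,T).
\]
The Poiseuille flow has density $1$, velocity $v_s=(h,0)$ with $h=x_2(1-x_2)$, and pressure $-2\nu x_1$. With $n$ the outward normal, we study
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\partial_t\rho+\dv(\rho v)=0&\text{in }Q_\infty,\\
\rho=1&\text{on }\Sigma_\infty\cap\{v\cdot n<0\},\\
\rho(\partial_tv+v\cdot\nabla v)-\nu\Delta v+\nabla p=0,\quad \dv v=0&\text{in }Q_\infty,\\
v=v_s+u_c&\text{on }\Sigma_\infty,\\
(\rho,v)|_{t=0}=(1+\rho_0,\,v_s+v_0)&\text{in }\Omega,
\end{array}\right.
\end{equation}
where the control $u_c$ is supported in $\Gamma_c$. For any $\beta>0$, Mitra \cite[Theorem 1.1]{Mi} constructed a finite dimensional feedback and a solution such that
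\begin{equation}\label{old}
\|e^{\beta t}(\rho-1)\|_{L^\infty(Q_\infty)}+\|e^{\beta t}(v-v_s)\|_{V^{2,1}(Q_\infty)}\le C(\|\rho_0\|_{L^\infty}+\|v_0\|_{H^1}).
\end{equation}
He assumes that $v_0$ is small in $H^1$, that $\rho_0$ is small in $L^\infty$, and that $\rho_0$ vanishes near the lateral walls. Our aim is to dispense with all three hypotheses.

\subsection{Functional framework}
The norm of $L^2(\Omega)$ is written $\|\cdot\|$. Let $V$ be the space of divergence free fields in $H^1_0(\Omega)$, with $\|z\|_V=\|\nabla z\|$, and let $H$ be its closure in $L^2$. The space $V^{2,1}(Q_T)$ consists of the divergence free fields in $L^2(0,T;H^2)\cap H^1(0,T;L^2)$.

Fix any $0<m\le1\le M$. A datum $(\rho_0,v_0)$ is \emph{admissible} if $m\le1+\rho_0\le M$ a.e.\ and $v_0\in V$. A \emph{solution} on $[0,T]$ is a pair $(\rho,v)\in L^\infty(Q_T)\times V^{2,1}(Q_T)$ satisfying \eqref{sys}, the density equations being understood as in Lemma \ref{transport}. We always write $\sigma=\rho-1$ and $y=v-v_s$.

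We use the notation
\[
a^\perp=(-a_2,a_1),\quad \np=(-\partial_2,\partial_1),\quad \{f,g\}=\np f\cdot\nabla g,\quad \dG=\operatorname{dist}(\cdot,\Gamma).
\]
Hardy's inequalities read $\|z/\dG\|\le C\|\nabla z\|$ on $H^1_0$ and $\|\varphi/\dG^2\|\le C\|\varphi\|_{H^2}$ on $H^2_0$.

A \emph{profile} is a field $f\in C_c^\infty(\Gamma_c;\R^2)$ with $\int f\cdot n=0$. Extended by zero to $\Gamma$, it is the trace of the smooth divergence free field $\np[\vartheta(x_1)(x_1f_2(x_2)-\int_0^{x_2}f_1)]$. Here and below, $\vartheta$ is a smooth cutoff equal to $1$ near $0$ and vanishing beyond $\min(1,d)/3$. A \emph{signal} on $[0,T]$ is a finite linear combination of profiles with coefficients in $C_c^\infty(0,T)$.

\subsection{The main result}
Our control law involves times $0=t_0<t_1<\cdots\to\infty$, a function $u_*$ which is a signal on each $[t_{k-1},t_k]$, a number $\delta>0$, profiles $g_1,\dots,g_{N_c}$, and a bounded linear map $\mathcal K:L^2(\Omega)\times\R^{N_c}\to\R^{N_c}$. Let $t_*$ be the first of the times $t_k$ at which $\|v(t_k)-v_s\|_V\le\delta$. We set
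\begin{equation}\label{law}
\left\{\begin{array}{ll}
u_c=u_*&\text{for }t\le t_*,\\
u_c=\sum_ja_j(t)g_j,\quad a'=\mathcal K(v-v_s,a),\quad a(t_*)=0&\text{for }t\ge t_*.
\end{array}\right.
\end{equation}
For $r>0$ let $S_r=\{x\in\Omega:h(x)<r\}$ and $S'_r=S_r\cap\{|x_1-d/2|<d/4\}$.

\begin{thm}\label{main}
Let $\nu,\beta>0$ and $0<m\le1\le M$. There is a law \eqref{law}, independent of the initial datum and with values in a finite dimensional space of profiles, with the following properties. For every admissible datum, \eqref{sys}, \eqref{law} has a solution. Every maximal solution is global and has $t_*<\infty$. If $\|v_0\|_V\le R$, it satisfies
\begin{align}
\|e^{\beta t}(v-v_s)\|_{V^{2,1}(Q_\infty)}&\le C_R\|v_0\|_V,\label{mainv}\\
\|\rho(t)-1\|_{L^p(\Omega)}&\le\|\rho_0\|_{L^p(S_{C_R/t})}\qquad(t>0,\ 1\le p\le\infty),\label{mainrho}
\end{align}
where $C_R$ depends on the datum only through $R$.
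\end{thm}

In particular $\|\rho(t)-1\|_{L^p}=O(t^{-1/p})$. If $\rho_0$ vanishes on some $S_r$, then $\rho(t)=1$ for $t\ge C_R/r$, so \eqref{old} holds without any smallness assumption. No other control that stabilizes the velocity improves the order of \eqref{mainrho}.

\begin{thm}\label{sharp}
Let $(\rho,v)$ be a global solution of \eqref{sys}, for any control vanishing on the lateral walls, such that $\int_0^\infty\|v-v_s\|_{H^2}\,dt\le B$. There are $c,C>0$, depending only on $d$ and $B$, such that for $1\le p\le\infty$ and $t\ge1$,
\begin{equation}\label{twosided}
\|\rho_0\|_{L^p(S'_{c/t})}\le\|\rho(t)-1\|_{L^p(\Omega)}\le\|\rho_0\|_{L^p(S_{C/t})}.
\end{equation}
The upper bound holds for all $t>0$.
\end{thm}

Thus, if $\rho_0$ is a nonzero constant, however small, no control achieves \eqref{old}. If the velocity is stabilized, $\|\rho(t)-1\|_{L^p}$ is then of exact order $t^{-1/p}$.

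\subsection{Decomposition of the boundary and potential flows}\label{pot}
Fix an open segment $\Gamma'\Subset\Gamma_c$ and a function $\chi\in C^\infty(\overline\Omega;[0,1])$ equal to $1$ near $\Gamma\setminus\Gamma_c$ and to $0$ near $\overline{\Gamma'}$. Let $\cH$ be the space of real harmonic $\psi\in C^\infty(\overline\Omega)$ vanishing on $\Gamma\setminus\Gamma'$. By reflection, near a corner each $\psi\in\cH$ is odd in both local coordinates. Let $\cH_0$ be the subspace where $\partial_1\partial_2\psi=0$ at the four corners. Its elements vanish there to fourth order.

Attach to $\Omega$ a bump $\{-b(x_2)<x_1\le0\}$, where $b\ge0$ is smooth and positive exactly on $\Gamma'$. Let $\Phi=\Phi_1+i\Phi_2$ map the enlarged domain conformally onto the upper half plane, with a tip of the bump sent to $\infty$. By the theorems of Carath\'eodory and Kellogg--Warschawski \cite[Chapters 2, 3]{Po}, and by reflection at the corners, $\Phi$ is smooth and injective on $\overline\Omega$. Moreover $\Phi_2\in\cH$ and $\Phi_2>0$ in $\Omega$.

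Near a corner $z_c$ we have $\Phi(z)=\Phi(z_c)+c(z-z_c)^2+\cdots$ with $c$ real and nonzero. For a real polynomial $P$, the function $\operatorname{Im}P(\Phi)\in\cH$ has mixed derivative $2cP'(\Phi(z_c))$ at $z_c$. Hence
\begin{equation}\label{corner}
\text{the four corner values of }\partial_1\partial_2\psi\text{ can be prescribed freely within }\cH.
\end{equation}

\subsection{Strategy}
(i) Since $v_s\cdot\nabla v_s=0$, the field $v_s$ solves the momentum equation for every density. This allows the linear feedback of \cite{Mi} to stabilize small velocity perturbations at any admissible density.

(ii) A large flow may trap density in eddies. We expel it with a rapidly accelerating potential flow. The acceleration dominates both the boundary layer and the initial velocity, and a harmonic moment of $|\rho-1|$ becomes almost monotone.

(iii) Once the density is close to $1$ in $L^1$, we use a fast oscillating potential flow. On average, vorticity is then transported by the mean velocity plus a Stokes drift. The key point is that this drift can be prescribed approximately in the whole channel, while the oscillation is weak on the uncontrolled boundary. We choose a drift which cancels $v_s$ outside a thin layer. The averaged system then attracts all states to a small neighborhood of $v_s$.

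\subsection{Bibliographical comments}
The closest work is \cite{Mi}, whose linear feedback builds on \cite{RT,NR}. Local controllability of the non-homogeneous equations, with an additional control on the density, is proved in \cite{BEG}.

For constant density, global controllability is known with Navier conditions \cite{CMS}, and with no-slip walls in a rectangle if a small distributed force is allowed \cite{CMSZ}. In a periodic channel, \cite{BKW} obtains global $L^2$ decay along strong solutions, using a pressure dependent control on both walls. To our knowledge, global stabilization from a small part of the inlet at arbitrary viscosity is new even for $\rho\equiv1$. For the difficulty of moving fluid particles in the presence of no-slip walls, see \cite{HLS}.

Several tools are borrowed. Flushing by large potential flows goes back to Coron \cite{Co}. Fast oscillating controls were used for the Navier--Stokes equations by Agrachev and Sarychev \cite{AS}. The averaged equation of Section \ref{osc} is that of Craik and Leibovich \cite{CL}, and its slip velocity is the classical steady streaming \cite{LH}; see \cite{IM} for an asymptotic derivation with vibrating walls. Lemma \ref{drift} is a quantitative relative of the completeness of products of harmonic functions in the linearized local Calder\'on problem \cite{DKSU}. Our boundary cutoffs follow Hopf \cite{Ho} and Doering and Constantin \cite{DC}.

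\subsection{Outline}
Section \ref{loc} treats the Cauchy problem and step (i). Section \ref{dens} contains the proof of Theorem \ref{sharp} and step (ii). Section \ref{osc} is step (iii). Theorem \ref{main} is proved in Section \ref{fin}, and Section \ref{com} records its limits.

\section{Local stabilization of the velocity}\label{loc}
Constants may depend on $\nu,d,L,\beta,m,M$.

\subsection{The Cauchy problem}
We use the following result from \cite[Theorems VI.1.3, VI.1.6, VI.1.9]{BF}. Write $D_t=\partial_t+v\cdot\nabla$.

\begin{lem}\label{transport}
Let $v\in L^2(0,T;H^2)$ be divergence free and let $\rho_0\in L^\infty$. The equation $D_t\sigma=0$ has a unique bounded weak solution with initial value $\rho_0$ and zero inflow trace. It lies in $C([0,T];L^p)$ for $p<\infty$ and has a bounded trace $\sigma_\Gamma$. For $F\in C^1(\R)$ with $F(0)=0$ and Lipschitz $\phi$,
\begin{equation}\label{ren}
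\Big[\int_\Omega F(\sigma)\phi\Big]_{t'}^{t''}=\int_{t'}^{t''}\!\!\int_\Omega F(\sigma)D_t\phi-\int_{t'}^{t''}\!\!\int_\Gamma F(\sigma_\Gamma)\,\phi\,(v\cdot n)_+ .
\end{equation}
If $v_k\to v$ in $L^1(Q_T)$ and $v_k\cdot n\to v\cdot n$ in $L^1(\Sigma_T)$, the corresponding solutions converge in $C([0,T];L^p)$ for $p<\infty$.
\end{lem}

By approximation, \eqref{ren} also holds for continuous $F$, and for bounded $\phi$ with $\nabla\phi\in L^\infty$ and $\partial_t\phi\in L^1(0,T;L^\infty)$. Taking $\phi=1$ shows that $m\le\rho\le M$ for admissible data, and that
\begin{equation}\label{mono}
t\mapsto\|\sigma(t)\|_{L^1}\text{ is nonincreasing, whatever the control.}
\end{equation}

Let $W$ be divergence free, smooth in $x$, $H^1$ in $t$, and equal to $v$ on $\Gamma$. Put $z=v-W$. Approximating $|z|^2$ in \eqref{ren}, we find that every solution satisfies
\begin{equation}\label{energy}
\frac12\frac d{dt}\int\rho|z|^2+\nu\|\nabla z\|^2=-\int\rho(\partial_tW+v\cdot\nabla W)\cdot z-\nu\int\nabla W:\nabla z.
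\end{equation}

Next, for measurable $m\le\rho\le M$ and $f\in L^2(Q_T)$, consider
\begin{equation}\label{lin}
\rho\,\partial_tz-\nu\Delta z+\nabla q=f,\qquad \dv z=0,\qquad z|_\Gamma=0,\qquad z(0)\in V.
\end{equation}
Testing with $\partial_tz$ and using the $H^2$ estimate for the Stokes system in a convex polygon \cite{KO}, we get
\begin{equation}\label{high}
\frac d{dt}\|\nabla z\|^2+c\big(\|\partial_tz\|^2+\|z\|_{H^2}^2\big)\le C\|f\|^2.
\end{equation}
By the method of continuity from $\rho\equiv1$, \eqref{lin} has a unique solution in $V^{2,1}(Q_T)$.

When the feedback of \eqref{law} acts, we write $y=Ga+z$, where $Ga$ is the smooth extension of $\sum a_jg_j$. We set $N^2=\|\nabla z\|^2+|a|^2$ and allow $a(0)\ne0$.

\begin{lem}\label{cauchy}
Let the initial density be admissible and let $T>0$.

(i) For a given signal and $\|v_0\|_V\le R$, solutions exist and extend to $[0,T]$. They are bounded in $V^{2,1}(Q_T)\cap C([0,T];H^1)$, uniformly in the datum.

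(ii) With the feedback, or with $u_c=0$ and $a=0$, there are $\eta_T,C_T>0$ such that the following holds. If $N(0)\le\eta_T$, solutions exist, extend to $[0,T]$, and satisfy
\[
\|y\|_{V^{2,1}(Q_T)}+\|a\|_{H^1(0,T)}+\sup_{[0,T]}N\le C_TN(0).
\]
\end{lem}
\begin{proof}
We first prove local existence with the feedback. For a signal, omit $a$ and take for $W$ a fixed smooth extension of the boundary data. Consider the pairs $(\hat z,\hat a)$ with the prescribed initial values, with $\hat z|_\Gamma=0$, and with norm at most $B$ in
\[
\big(V^{2,1}(Q_T)\cap L^\infty(0,T;V)\big)\times\big(H^1(0,T)\cap L^\infty(0,T)\big).
\]
They form a convex compact subset of $L^2(0,T;V)\times C([0,T])$.

Put $\hat v=v_s+G\hat a+\hat z$, and let $\rho$ be transported by $\hat v$. Solve $a'=\mathcal K(\hat v-v_s,\hat a)$. Then solve \eqref{lin} with $f=-\rho(\partial_tW+\hat v\cdot\nabla\hat v)+\nu\Delta W$, where $W=v_s+Ga$. Since $\|\hat v\cdot\nabla\hat v\|\le C\|\hat v\|_{H^1}^{3/2}\|\hat v\|_{H^2}^{1/2}$, for $T\le1$ the pair $(z,a)$ has norm at most $CN(0)+C(B)T^{1/4}$. So our set is invariant for $B$ large and $T$ small. The map is continuous by Lemma \ref{transport} and uniqueness for \eqref{lin}. Schauder's theorem gives a solution, on a time interval controlled by $N(0)$.

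It remains to prove a priori bounds. In case (i), \eqref{energy} and Gronwall's lemma bound $z$ in $L^\infty(0,T;H)\cap L^2(0,T;V)$. From $\|z\cdot\nabla z\|^2\le C\|z\|\|\nabla z\|^2\|z\|_{H^2}$ and \eqref{high} we get
\[
\frac d{dt}\|\nabla z\|^2+c\big(\|\partial_tz\|^2+\|z\|_{H^2}^2\big)\le C(1+\|z\|^2\|\nabla z\|^2)(1+\|\nabla z\|^2),
\]
and Gronwall's lemma applies again. In case (ii), we use the equation
\begin{equation}\label{yeq}
\rho(\partial_ty+v_s\cdot\nabla y+y\cdot\nabla v_s+y\cdot\nabla y)-\nu\Delta y+\nabla q=0,
\end{equation}
which has no source term. Together with \eqref{high}, it gives
\[
(N^2)'+c\big(\|\partial_tz\|^2+\|z\|_{H^2}^2\big)\le C(N^2+N^6).
\]
The claim follows.
\end{proof}

We recall Hopf's construction. Write $v_s=\np\psi_P$ and $D=x_1(d-x_1)x_2(1-x_2)$. Let $\theta=\theta_0(-\kappa'\log D)$, where $\theta_0$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $|\nabla^k\theta|\le C\kappa'\dG^{-k}$ for $k=1,2$, and $\supp\theta$ shrinks to $\Gamma$ as $\kappa'\to0$. So for each $\kappa>0$, a small $\kappa'$ gives $\psi_\kappa=(1-\theta)\psi_P\in C_c^\infty(\Omega)$ with
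\begin{equation}\label{hopf}
W_\kappa:=v_s-\np\psi_\kappa,\qquad \dG|W_\kappa|+\dG^2|\nabla W_\kappa|\le\kappa.
\end{equation}

\begin{lem}\label{free}
Let $u_c=0$ and let the datum be admissible.

(i) There is $R_0$ such that for each $R$ there is $T_R$ for which $\|v_0\|_V\le R$ implies $\|y(T_R)\|_V\le R_0$.

(ii) For each $\delta>0$ there is $\eta>0$ such that $\int_0^1\|y\|^2\le\eta$ implies $\|y(1)\|_V\le\delta$.
\end{lem}
\begin{proof}
(i) Use \eqref{energy} with $W=W_\kappa$ and a fixed small $\kappa$. Hardy's inequality gives
\[
\frac d{dt}\int\rho|z|^2+\nu\|\nabla z\|^2\le C.
\]
Hence $\int_{T-1}^T\|\nabla y\|^2\le C'$ for large $T=T_R$, with $C'$ independent of $R$. Apply Lemma \ref{cauchy}(i) from a time in $[T-1,T]$ at which $\|\nabla y\|^2\le C'$.

(ii) Here \eqref{energy} with $W=v_s$ gives $\frac d{dt}\int\rho|y|^2+2\nu\|\nabla y\|^2\le C\|y\|^2$. Multiplying by $t$ and integrating, we obtain $\int_{1/2}^1\|\nabla y\|^2\le C\eta$. Conclude in the same way, using Lemma \ref{cauchy}(ii).
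\end{proof}

\subsection{The feedback for an arbitrary density}
The next statement is \cite[Lemma 2.10 and Proposition 2.14]{Mi}, applied with the rate $\beta+1$ and rewritten without the exponential change of unknowns. It fixes the $g_j$ and $\mathcal K$ in \eqref{law}.

\begin{prop}\label{oseen}
There are profiles $g_1,\dots,g_{N_c}$ and a bounded linear map $\mathcal K$ such that every solution $(y,a)\in V^{2,1}(Q_T)\times H^1(0,T)$ of
\[
\partial_ty+v_s\cdot\nabla y+y\cdot\nabla v_s-\nu\Delta y+\nabla q=0,\qquad y|_\Gamma=\sum a_jg_j,\qquad a'=\mathcal K(y,a)
\]
satisfies $\|y(t)\|+|a(t)|\le Ce^{-(\beta+1)t}(\|y(0)\|+|a(0)|)$, with $C$ independent of $T$.
\end{prop}

\begin{prop}\label{local}
There are $\delta,C>0$ with the following property. For every admissible datum with $\|v_0\|_V\le\delta$, and the feedback started from $a(0)=0$, all maximal solutions are global and satisfy $\|e^{\beta t}y\|_{V^{2,1}(Q_\infty)}\le C\|v_0\|_V$.
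\end{prop}
\begin{proof}
\emph{Step 1: $\rho_0$ small in $L^1$.} By Proposition \ref{oseen} and the energy estimate, there is $T\ge1$ such that solutions of the linear system satisfy
\[
\int_T^{T+1}N^2\le\tfrac18e^{-2\beta(T+1)}N(0)^2.
\]
We claim that there is $\delta_1\in(0,\eta_{T+1}]$ such that nonlinear solutions satisfy the same inequality with $\frac14$ in place of $\frac18$ whenever $N(0)\le\delta_1$ and $\|\rho_0\|_{L^1}\le\delta_1$.

Otherwise take counterexamples with $N_k(0)\to0$ and $\|\rho_{0,k}\|_{L^1}\to0$. By Lemma \ref{cauchy}(ii), $(y_k,a_k)/N_k(0)$ is bounded in $V^{2,1}(Q_{T+1})\times H^1(0,T+1)$. A subsequence converges weakly there, and strongly in $L^2(0,T+1;H^1)\times C([0,T+1])$. By \eqref{mono}, $\sigma_k\to0$ in $L^2(Q_{T+1})$. Passing to the limit in \eqref{yeq}, we get a solution of the linear system with $N(0)\le1$ which contradicts the choice of $T$.

Hence $N(s_1)\le\frac12e^{-\beta s_1}N(0)$ for some $s_1\in[T,T+1]$. By \eqref{mono} we can iterate. We obtain times with $T\le s_{k+1}-s_k\le T+1$ and $N(s_k)\le2^{-k}e^{-\beta s_k}N(0)$. Summing the bounds of Lemma \ref{cauchy}(ii) gives $\|e^{\beta t}y\|_{V^{2,1}(Q_\infty)}\le CN(0)$.

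\emph{Step 2: general $\rho_0$.} Take $F=|\cdot|$ and $\phi=x_1-d\le0$ in \eqref{ren}. This gives $\int_{Q_{T'}}|\sigma|v_1\le d\|\rho_0\|_{L^1}$, and so
\[
\int_0^{T'}\!\!\int|\sigma|h\le C+M\|y\|_{L^1(Q_{T'})}.
\]
Recall that $h>0$ in $\Omega$ and $|\sigma|\le M$. By \eqref{mono}, for a large $T'$ independent of the datum, $\|y\|_{L^1(Q_{T'})}\le1$ implies $\|\sigma(T')\|_{L^1}\le\delta_1$. For small $\delta$, Lemma \ref{cauchy}(ii) ensures both $\|y\|_{L^1(Q_{T'})}\le1$ and $N(T')\le C_{T'}\|v_0\|_V\le\delta_1$. Step 1 then applies from time $T'$.
\end{proof}

\section{Stability of the continuity equation}\label{dens}
\subsection{The optimal rate}
\begin{proof}[Proof of Theorem \ref{sharp}]
On the lateral walls $y=0$, and $\nabla y_2=0$ because $\dv y=0$. The embedding $H^2\subset C^{1/2}$ gives $|y_1|\le C\|y\|_{H^2}h^{1/2}$. On a square of side $r$ with one side on a wall, the Poincar\'e and Sobolev inequalities and scaling give $|y_2|\le Cr\|\nabla^2y_2\|$. Hence $|y_2|\le C\|y\|_{H^2}h$. With $\Lambda(t)=C\int_0^t\|y\|_{H^2}$ and $E=e^{\Lambda(\infty)}$, we therefore have
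\[
D_t(he^{-\Lambda})\le0\le D_t(he^{\Lambda}),\qquad |v_1-h|\le\Lambda'h^{1/2}\le\Lambda'.
\]
Let $f$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Fix $t$ and $p<\infty$. We use \eqref{ren} on $[0,t]$ with $F=|\cdot|^p$.

For the upper bound, take $r=E(d+\Lambda(\infty)+1)/t$ and
\[
\phi(x,s)=1-\big(1-f(he^{\Lambda(s)}/r)\big)\,f\big(1+rs/E-x_1-\Lambda(s)\big).
\]
The first factor of the product is nondecreasing along the flow. Where it is nonzero we have $h>r/E$, so the second factor is nondecreasing too. Thus $D_t\phi\le0$. Also $\phi\ge0$, $\phi(\cdot,0)\le1_{S_{2r}}$ and $\phi(\cdot,t)=1$. The upper bound follows.

For the lower bound, take $r=c/t$ and $\ell(s)=2Ers+(2Er)^{1/2}\Lambda(s)$. Choose $c$ so small that $\ell(t)\le d/6$ for every $t\ge1$. Let $g$ be smooth and nonincreasing, equal to $1$ on $(-\infty,d/4]$ and to $0$ on $[d/3,\infty)$. Set
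\[
\phi(x,s)=f(he^{-\Lambda(s)}/r)\,g\big(|x_1-d/2|-\ell(s)\big).
\]
On the support of the first factor $|v_1|\le\ell'$, so $D_t\phi\ge0$. The boundary term vanishes, since $\phi=0$ on the vertical sides and $v\cdot n=0$ on the walls. As $\phi\le1$ and $\phi(\cdot,0)\ge1_{S_r'}$, the lower bound follows. The case $p=\infty$ is obtained by letting $p\to\infty$.
\end{proof}

\subsection{Expelling the density from an arbitrary state}
Let $\xi=\np\Phi_2$. Then $\xi\ne0$ in $\Omega$, and $\xi=\nabla\theta$ for a smooth $\theta\le0$. The trace $g_0$ of $\np((1-\chi)\Phi_2)$ is a profile.

\begin{prop}\label{flush}
For all $R,\eta>0$ there is a signal $\lambda(t)g_0$ on $[0,3]$ such that $\|\sigma(3)\|_{L^1}\le\eta$ for every solution with admissible datum and $\|v_0\|_V\le R$.
\end{prop}
\begin{proof}
Let $K\ge2$ be large. In this proof, $C$ is independent of $K$ and $R$. On $[0,1]$, let $\lambda$ be a smooth function which vanishes near $0$ and joins smoothly, at $t=1$, the function
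\[
\lambda(t)=\frac K{1-K^2(t-1)}.
\]
For $t\ge1$ we have $\lambda'=K\lambda^2$. In the time variable $s=\int_1^t\lambda$, which runs over $[0,\infty)$, this reads $\lambda=Ke^{Ks}$. We will follow this formula up to a finite value of $s$, and then bring $\lambda$ smoothly to zero before $t=3$.

\emph{Step 1: the energy inequality.} Let $\zeta$ be smooth, zero near $0$ and equal to $1$ on $[1,\infty)$. Let $r_1,\dots,r_4$ be the distances to the four sides, and let $\ell=\kappa/\lambda$ for a small fixed $\kappa$. Put
\[
B=\np\Big(\chi\Phi_2\Big(1-\prod_i\zeta(r_i/\ell)\Big)\Big),\qquad W=v_s+\lambda(\xi-B),\qquad z=v-W.
\]
Then $W=v$ on $\Gamma$. The field $B$ is supported in $\{\dG\le\ell\}$. Since $\chi\Phi_2=0$ on $\Gamma$, it satisfies
\[
|B|+\ell|\nabla B|\le C,\qquad |\partial_tB|\le C\lambda'/\lambda,
\]
with $C$ independent of $\kappa$. Hardy's inequality gives $\int_{\{\dG\le\ell\}}|z|\le C\ell^{3/2}\|\nabla z\|$. Also $\int\rho\,\xi\cdot z=\int\sigma\xi\cdot z$, because $\xi$ is a gradient. The terms on the right of \eqref{energy} therefore satisfy
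\begin{align*}
\Big|\int\rho\,\partial_tW\cdot z-\lambda'\!\int\sigma\xi\cdot z\Big|&\le C\lambda'\ell^{3/2}\|\nabla z\|,\\
\Big|\int\rho\,(z\cdot\nabla W)\cdot z\Big|&\le C\lambda\|z\|^2+C\kappa\|\nabla z\|^2,\\
\Big|\int\rho\,(W\cdot\nabla W)\cdot z\Big|&\le C\lambda^2\|z\|+C\lambda^2\ell^{1/2}\|\nabla z\|,\\
\Big|\int\nabla W:\nabla z\Big|&\le C\lambda\ell^{-1/2}\|\nabla z\|.
\end{align*}
Fix $\kappa$ so that $C\kappa\le\nu/2$. Since $\lambda\ge K$, we have $(\lambda')^2\ell^3\le CK^2\lambda\le C\lambda^3$. Young's inequality yields
\[
\frac12\frac d{dt}\int\rho|z|^2+\lambda'\int\sigma\xi\cdot z\le C\lambda\|z\|^2+C\lambda^3.
\]
For $w=z/\lambda$, in the time $s$, this becomes
\begin{equation}\label{darcy}
\frac12\frac d{ds}\int\rho|w|^2+K\int\big(\rho|w|^2+\sigma\xi\cdot w\big)\le C(1+\|w\|^2).
\end{equation}
For large $K$ it follows that $\frac d{ds}\int\rho|w|^2+K\int\rho|w|^2\le CK$. By Lemma \ref{cauchy}(i), $\|w\|$ at $s=0$ is bounded in terms of $K$ and $R$. So $\|w\|\le C$ for $s\ge s_0$, for some $s_0=s_0(K,R)$. Integrating \eqref{darcy} over $I=[s_0,s_0+K]$ and dividing by $K$, we get
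\begin{equation}\label{A1}
\int_I\int\big(\rho|w|^2+\sigma\xi\cdot w\big)\,dx\,ds\le C.
\end{equation}

\emph{Step 2: a monotone moment.} Use \eqref{ren} with $F=|\cdot|$ and $\phi=\theta\le0$. It gives $\int_I\int|\sigma|\,(v/\lambda)\cdot\xi\,dx\,ds\le C$. Since $\|v/\lambda-\xi-w\|_{L^1}\le C/\lambda\le C/K$,
\begin{equation}\label{A2}
\int_I\int|\sigma|\big(|\xi|^2+\xi\cdot w\big)\,dx\,ds\le C.
\end{equation}
Because $\rho=1+\sigma$, the sum of the integrands in \eqref{A1} and \eqref{A2} satisfies
\[
|\sigma||\xi|^2+2\sigma_+\xi\cdot w+\rho|w|^2\ge\Big(|\sigma|-\frac{\sigma_+^2}\rho\Big)|\xi|^2=\Big(\sigma_-+\frac{\sigma_+}\rho\Big)|\xi|^2\ge\frac{|\sigma||\xi|^2}M.
\]
Hence $\int|\sigma||\xi|^2\le C/K$ at some $s\in I$. At that time
\[
\|\sigma\|_{L^1}\le CK^{-1/2}+M\,\big|\{|\xi|^2\le K^{-1/2}\}\big|,
\]
which is at most $\eta$ for large $K$. Switch $\lambda$ off after $s=s_0+K$, and conclude with \eqref{mono}.
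\end{proof}

\section{Global control of the velocity at constant density}\label{osc}
In this section $\rho\equiv1$. We prove the following.

\begin{prop}\label{global}
For all $R,\eta>0$ there are $T>1$ and a signal on $[0,T]$, vanishing on $[T-1,T]$, such that $\int_{T-1}^T\|y\|^2\le\eta$ for every solution with $\rho_0=0$ and $\|v_0\|_V\le R$.
\end{prop}

\subsection{Drifts generated by potential flows}
Let $|\psi|_*$ be the maximum of $|\partial_s^k\partial_n\psi|$, $0\le k\le3$, over the parts of the four sides lying in $\supp\chi$. Here $s$ is arclength along the side.

\begin{lem}\label{drift}
For every $\varphi\in C_c^\infty(\Omega)$ and $\kappa>0$ there are finitely many $\psi_j,\tilde\psi_j\in\cH_0$ such that
\[
\Big\|\varphi-\sum_j\{\psi_j,\tilde\psi_j\}\Big\|_{C^1(\overline\Omega)}\le\kappa,\qquad\sum_j\big(|\psi_j|_*^2+|\tilde\psi_j|_*^2\big)\le\kappa.
\]
\end{lem}
\begin{proof}
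The sums $\sum\{\psi_j,\tilde\psi_j\}$ subject to the second condition form a convex symmetric set. Suppose $\varphi$ is not in its closure in $C^1(\overline\Omega)$. By the Hahn--Banach theorem and homogeneity, there is $\mathcal T\in C^1(\overline\Omega)'$ with $\mathcal T(\varphi)\ne0$ and
\begin{equation}\label{HB}
|\mathcal T(\{\psi,\tilde\psi\})|\le C\big(|\psi|_*^2+|\tilde\psi|_*^2\big).
\end{equation}
This bound extends, with a larger constant, to the complexification of $\cH_0$.

Let $P\ne0$ be a real polynomial whose zeros are the images under $\Phi$ of the four corners. For $k,\lambda\in\R$, choose entire functions $F,\tilde F$ with
\[
F'(z)=P(z)e^{i(k+\lambda)z/2},\qquad \tilde F'(z)=P(z)e^{i(k-\lambda)z/2}.
\]
Set $\psi=(F(\Phi)-F(\overline\Phi))/2i$, and define $\tilde\psi$ likewise. These functions lie in the complexification of $\cH_0$. On $\Gamma\cap\supp\chi$, $\Phi$ is real and $\partial_n\psi=F'(\Phi)\partial_n\Phi_2$. So $|\psi|_*+|\tilde\psi|_*\le C(1+|k|+|\lambda|)^3$.

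Using $\{\Phi,\overline\Phi\}=-2i|\Phi'|^2$, we compute
\[
\{\psi,\tilde\psi\}=\frac{|\Phi'|^2}{2i}\big(F'(\Phi)\tilde F'(\overline\Phi)-F'(\overline\Phi)\tilde F'(\Phi)\big)=iJe^{ik\Phi_1}\sinh(\lambda\Phi_2),\qquad J=|\Phi'P(\Phi)|^2.
\]
For fixed $k$, the function $\lambda\mapsto\mathcal T(Je^{ik\Phi_1}\sinh\lambda\Phi_2)$ is entire of exponential type. It is $O(|\lambda|^6)$ on the real axis by \eqref{HB}. It is $O(|\lambda|)$ on the imaginary axis because $\mathcal T$ has order one. By the Phragm\'en--Lindel\"of principle in each quadrant, it is a polynomial of degree at most $6$.

Differentiating in $\lambda$ and then in $k$, we get $\mathcal T(J\Phi_2^7\,Q(\Phi_1,\Phi_2^2))=0$ for every polynomial $Q$. By approximation the same holds for all $Q\in C^1(\R^2)$. Now $J\Phi_2^7>0$ in $\Omega$, and $(\Phi_1,\Phi_2^2)$ is a diffeomorphism of $\Omega$ onto an open set. So $\varphi=J\Phi_2^7\,Q(\Phi_1,\Phi_2^2)$ for some $Q\in C_c^\infty(\R^2)$. Thus $\mathcal T(\varphi)=0$, a contradiction.
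\end{proof}

Let $\kappa\in(0,1)$ and $T>3$; they will be fixed at the end. Apply Lemma \ref{drift} to $\varphi=-2\psi_\kappa$, with $\psi_\kappa$ from \eqref{hopf}. Choose $\alpha\in C_c^\infty((0,T-1);[0,1])$ with $\alpha=1$ on $[1,T-2]$ and $|\alpha'|\le2$.

From now on, $C_0$ denotes constants depending only on $\nu$, $\Omega$ and the cutoffs $\chi,\vartheta$. Constants $C,c$ may also depend on $\kappa,T,R$ and on the functions $\psi_j,\tilde\psi_j$, but never on the small parameter $\e$. Functions of $\tau$ are $2\pi$-periodic, with mean $\langle\cdot\rangle$, and are evaluated at $\tau=t/\e^2$.

With $k_j=4^j$, put
\[
\psi^0(x,\tau)=\sum_jk_j^{1/2}\big(\psi_j\cos k_j\tau+\tilde\psi_j\sin k_j\tau\big),\qquad \xi=\np\psi^0,\qquad u_S=\frac12\np\sum_j\{\psi_j,\tilde\psi_j\}.
\]
Let $X$ be the primitive of $\xi$ in $\tau$ with zero mean. Orthogonality of the modes and the Jacobi identity give, for smooth $\varphi$,
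\begin{equation}\label{stokes}
-\big\langle\xi\cdot\nabla(X\cdot\nabla\varphi)\big\rangle=\frac12\sum_j\big(\{\psi_j,\{\tilde\psi_j,\varphi\}\}-\{\tilde\psi_j,\{\psi_j,\varphi\}\}\big)=u_S\cdot\nabla\varphi.
\end{equation}
By \eqref{hopf} and Lemma \ref{drift},
\begin{equation}\label{cancel}
\dG|v_s+u_S|\le C_0\kappa.
\end{equation}

\subsection{An oscillating approximate solution}
\begin{lem}\label{approx}
For $0<\e<1$ there is a smooth divergence free field $U=\e^{-1}\alpha\xi+U_1+U_2$ on $\overline{Q_T}$ with the following properties.

(a) $U=v_s$ at times when $\alpha=0$, and $(U-v_s)|_\Gamma$ is a signal.

(b) $U_1=v_s+\alpha\xi^1+\alpha^2\bar u+O(\e)$ in $C^1(\overline\Omega)$. The fields $\xi^1(x,\tau)$ and $\bar u(x)$ are smooth, divergence free and independent of $\e$. They satisfy $\curl\xi^1=0$, $\langle\xi^1\rangle=0$ and $\|\bar u\|_{C^1}\le C_0\kappa$.

(c) $|U_2|+\e|\nabla U_2|\le C\e^{-1}e^{-c\dG/\e}$ and $\dG|U_2|\le C_0\sqrt\kappa+C\e$.

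(d) For a smooth field $F(x,t,\tau)$ independent of $\e$,
\[
\|\partial_tU+U\cdot\nabla U-\nu\Delta U-\e^{-1}\partial_\tau F\|_{V'}\le C.
\]
\end{lem}
\begin{proof}
On each side use direct coordinates $(s,r)$, where $r$ is the distance to the side, and put $Y=r/\e$. We take $U=\np\Psi$, where
\begin{gather*}
\Psi=\Psi_{o}+\sum_{\rm sides}\Psi_l,\qquad \Psi_{o}=\psi_P+\e^{-1}\alpha\psi^0+\alpha\psi^1+\alpha^2\bar\psi+\e\psi^2,\\
\Psi_l=\vartheta(r)\big(\alpha\phi^0(s,Y,\tau)+\e\phi^1(s,Y,t,\tau)\big).
\end{gather*}
The field $U_2$ is $\np\sum\Psi_l$.

\emph{Step 1: the Stokes layer.} Let $A=\partial_r\psi^0|_{r=0}$ and $A_j=\partial_r(\psi_j-i\tilde\psi_j)|_{r=0}$. Let $\mu^2=i/\nu$ with $\re\mu>0$, and set
\[
\phi^0=\re\sum_j\mu^{-1}\chi A_j(s)\,e^{ik_j\tau-\mu\sqrt{k_j}\,Y},
\]
with $\chi$ evaluated on the side. Then $\partial_\tau\phi^0=\nu\partial_Y^2\phi^0$ and $\partial_Y\phi^0|_{Y=0}=-\chi A$. Since $\sum_j2^jYe^{-2^jY\re\mu}\le C_0$, we have
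\begin{equation}\label{lac}
Y|\partial_Y\phi^0|\le C_0\max_j\|\chi A_j\|_{L^\infty}\le C_0\sqrt\kappa.
\end{equation}

Because $\psi_j,\tilde\psi_j\in\cH_0$, the functions $\chi A_j$ are odd about each endpoint of the side and vanish there to third order. So the harmonic function with boundary values $-\phi^0|_{Y=0}$ is smooth on $\overline\Omega$, as one sees by expanding the data on each side in a sine series. Using \eqref{corner}, add to it an element of $\cH$ which cancels its mixed derivative at the corners. Doing this for each mode in $\tau$, we obtain a harmonic $\psi^1(x,\tau)$ of zero mean with
\[
\psi^1=-\phi^0|_{Y=0}\quad\text{on }\Gamma\setminus\Gamma'.
\]
At the corners $\nabla\psi^1=0$ and $\partial_1\partial_2\psi^1=0$. So $\partial_r\psi^1|_{r=0}$ vanishes to second order at the endpoints of each side. Put $\xi^1=\np\psi^1$.

\emph{Step 2: the second layer and the mean slip.} Define
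\begin{align*}
\mathcal G={}&-\alpha\,(\partial_s\psi_P)|_{r=0}\,\partial_Y^3\phi^0\\
&+\alpha^2\Big[(A+\partial_Y\phi^0)\,\partial_s\partial_Y^2\phi^0-\big(Y\partial_sA+\partial_s\phi^0-\partial_s\phi^0|_{Y=0}\big)\,\partial_Y^3\phi^0\Big].
\end{align*}
This is a finite sum of terms
\begin{equation}\label{form}
\alpha^p\,b(s)\,Y^qe^{-\lambda Y}e^{ik\tau},\qquad p\in\{1,2\},\quad q\in\mathbb N_0,\quad \re\lambda>0,\quad k\in\mathbb Z,
\end{equation}
where $b$ is smooth, supported in $\supp\chi$, and vanishes to second order at the endpoints. We solve
\begin{equation}\label{phi1}
(\partial_\tau-\nu\partial_Y^2)\partial_Y^2\phi^1=\mathcal G
\end{equation}
mode by mode, among real sums of the form \eqref{form}.

For $k\ne0$ there is a decaying homogeneous solution $e^{-\sqrt{ik/\nu}\,Y}$. We use it to impose
\[
\partial_Y(\phi^1-\langle\phi^1\rangle)|_{Y=0}=-\alpha\chi\,\partial_r\psi^1|_{r=0}.
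\]
For $k=0$ the decaying solution is unique, and
\[
\partial_Y\langle\phi^1\rangle|_{Y=0}=\frac1{2\nu}\int_0^\infty Y^2\langle\mathcal G\rangle\,dY=:-\alpha^2\gamma(s).
\]
The first line of $\mathcal G$ has zero mean, and distinct frequencies $k_j$ do not interact in $\langle\mathcal G\rangle$. The frequency $k_j$ contributes $\alpha^2k_j^{3/2}$ times a sum of fixed decaying functions of $\sqrt{k_j}\,Y$. Their coefficients are quadratic in $A_j$, $\chi A_j$, their conjugates and their first $s$-derivatives, and are supported in $\supp\chi$. The factor $k_j^{3/2}$ disappears on integration against $Y^2dY$. Therefore
\[
\|\gamma\|_{C^2}\le C_0\sum_j\big(|\psi_j|_*^2+|\tilde\psi_j|_*^2\big)\le C_0\kappa.
\]
We complete the definition of $\Psi$ by setting
\[
\bar\psi=\sum_{\rm sides}r\vartheta(r)\gamma(s),\qquad \bar u=\np\bar\psi,\qquad \psi^2=-\sum_{\rm sides}\vartheta(r)\,\phi^1|_{Y=0}.
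\]
Property (b) is now clear. Property (c) follows from \eqref{lac} and the exponential decay of $\phi^0,\phi^1$.

\emph{Step 3: the boundary values.} The contributions of one side to $\Psi_l$, $\bar\psi$ and $\psi^2$ vanish to second order on the adjacent sides, and identically near the opposite side. So on the part of a side near which $\chi=1$,
\begin{align*}
\Psi-\psi_P&=\alpha(\psi^1+\phi^0)+\e(\psi^2+\phi^1)=0,\\
\partial_r(\Psi-\psi_P)&=\e^{-1}\alpha(A+\partial_Y\phi^0)+\alpha\partial_r\psi^1+\alpha^2\gamma+\partial_Y\phi^1=0.
\end{align*}
Thus $U=v_s$ on a neighborhood of $\Gamma\setminus\Gamma_c$ in $\Gamma$. For fixed $\e$, $\Psi-\psi_P$ is a finite sum of smooth functions of $x$ multiplied by $\alpha$ or $\alpha^2$ and by trigonometric functions of $\tau$. This proves (a).

\emph{Step 4: the residual.} The curl of $\partial_tU+U\cdot\nabla U-\nu\Delta U$ is
\[
\mathcal N(\Psi)=\partial_t\Delta\Psi+\{\Psi,\Delta\Psi\}-\nu\Delta^2\Psi.
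\]
Since $\psi^0$ and $\psi^1$ are harmonic,
\[
\mathcal N(\Psi_o)=\e^{-1}\mathcal R+O(1),\qquad \mathcal R=\partial_\tau\Delta\psi^2+\alpha\{\psi^0,\Delta(\psi_P+\alpha^2\bar\psi)\}.
\]
As $\langle\mathcal R\rangle=0$, integration in $\tau$ and in $x_1$ gives a smooth periodic field $F$ with $\curl\partial_\tau F=\mathcal R$.

A single layer adds to $\mathcal N(\Psi_o)$ the terms
\begin{equation}\label{layer}
(\partial_t-\nu\Delta)\Delta\Psi_l+\{\Psi_o+\Psi_l,\Delta\Psi_l\}+\{\Psi_l,\Delta\Psi_o\}.
\end{equation}
On the $s$-support of the layer, $\psi^0=\bar\psi=0$ and $\psi^1=-\phi^0$ at $r=0$. Taylor's formula gives there
\begin{align*}
\partial_s(\Psi_o+\Psi_l)&=(\partial_s\psi_P)|_{r=0}+\alpha\big(Y\partial_sA+\partial_s\phi^0-\partial_s\phi^0|_{Y=0}\big)+O(\e(1+Y^2)),\\
\partial_r(\Psi_o+\Psi_l)&=\e^{-1}\alpha(A+\partial_Y\phi^0)+O(1+Y).
\end{align*}
We also have $\Delta\Psi_l=\e^{-2}\alpha\partial_Y^2\phi^0+\e^{-1}\partial_Y^2\phi^1+O(e^{-cY})$. This expansion can be differentiated in $s,Y,\tau$ and the slow time $t$. Recall that $\{f,g\}=\partial_sf\,\partial_rg-\partial_rf\,\partial_sg$. In \eqref{layer}, the terms of order $\e^{-4}$ cancel by the equation for $\phi^0$, and those of order $\e^{-3}$ cancel by \eqref{phi1}. What remains is $O(\e^{-2}e^{-cY})$.

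Opposite layers do not meet. Let $\Psi_{l}$ and $\Psi_{l'}$ be the layers of adjacent sides, at distances $r$ and $r'$. The second order vanishing at the corner gives
\[
|\nabla\Psi_l|\le C\big(\e^{-1}r'^2+r'\big)e^{-cr/\e},\qquad |\nabla\Delta\Psi_{l'}|\le C\e^{-3}e^{-cr'/\e}.
\]
So $\{\Psi_l,\Delta\Psi_{l'}\}=O(\e^{-2}e^{-cr/\e})$. Altogether,
\[
|\mathcal N(\Psi)-\e^{-1}\mathcal R|\le C\big(1+\e^{-2}e^{-c\dG/\e}\big)\le C\dG^{-2}.
\]
Every element of $V$ is $\np\varphi$ for some $\varphi\in H^2_0(\Omega)$. So the second Hardy inequality proves (d).
\end{proof}

\subsection{A uniform estimate}
Let $v^\e$ be a solution with the control $(U-v_s)|_\Gamma$ and with $\|v_0\|_V\le R$. Put $w^\e=v^\e-U$, so that $w^\e(0)=v_0$.

\begin{lem}\label{unif}
If $\kappa$ is small, depending only on $C_0$ and $\nu$, then $w^\e$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$ as $\e\to0$, uniformly in $v_0$.
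\end{lem}
\begin{proof}
Write $w=w^\e$. In $V'$ we have
\begin{equation}\label{weq}
\partial_tw-\nu\Delta w+(U+w)\cdot\nabla w+w\cdot\nabla U=-\e^{-1}\partial_\tau F-f,\qquad\|f\|_{V'}\le C.
\end{equation}
By (c) and Hardy's inequality,
\[
\Big|\int(w\cdot\nabla U_2)\cdot w\Big|=\Big|\int(w\cdot\nabla w)\cdot U_2\Big|\le(C_0\sqrt\kappa+C\e)\|\nabla w\|^2\le\frac\nu4\|\nabla w\|^2.
\]
Set $\mathcal Q(t,\tau,w)=\int(\alpha\,w\cdot\nabla X+F)\cdot w$. Testing \eqref{weq} with $w$ gives
\begin{equation}\label{first}
\frac12\frac d{dt}\|w\|^2+\frac\nu2\|\nabla w\|^2\le C(1+\|w\|^2)-\e^{-1}\partial_\tau\mathcal Q(t,\tau,w).
\end{equation}

We remove the last term by modifying the energy. Let $\Pi$ be the orthogonal projection of $L^2$ onto the span of the Stokes eigenfunctions with eigenvalue at most $\e^{-2}$. Then $\|w-\Pi w\|\le\e\|\nabla w\|$, and $\|\nabla\Pi g\|\le\e^{-1}\|g\|$ for $g\in L^2$. For small $\e$, the quantity
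\[
\mathcal E=1+\tfrac12\|w\|^2+\e\,\mathcal Q(t,\tau,\Pi w)
\]
is comparable to $1+\|w\|^2$. We have
\[
\frac d{dt}\,\e\mathcal Q(t,\tau,\Pi w)=\e^{-1}\partial_\tau\mathcal Q(t,\tau,\Pi w)+O(\e\mathcal E)+\e\int\partial_tw\cdot\phi,
\]
where $\phi=\Pi\big(\alpha(\nabla X+\nabla X^T)\Pi w+F\big)\in V$ satisfies $\|\phi\|+\e\|\nabla\phi\|\le C\mathcal E^{1/2}$.

The first term on the right cancels the last term of \eqref{first}, up to an error
\[
C\e^{-1}\mathcal E^{1/2}\|w-\Pi w\|\le C\mathcal E^{1/2}\|\nabla w\|.
\]
To estimate the third term we use \eqref{weq}, the bounds $|U|+\dG|\nabla U|\le C/\e$, and Hardy's inequality. The terms of \eqref{weq} other than $w\cdot\nabla w$ contribute at most $C\mathcal E^{1/2}(1+\|\nabla w\|)$. The nonlinear term contributes at most
\[
\e\|w\|_{L^4}\|\nabla w\|\|\phi\|_{L^4}\le C\e^{1/2}\mathcal E^{3/4}\|\nabla w\|^{3/2}.
\]
Young's inequality now gives
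\[
\mathcal E'+\frac\nu4\|\nabla w\|^2\le C\mathcal E+C\e^2\mathcal E^3.
\]
For small $\e$ this bounds $\mathcal E$ and $\int\|\nabla w\|^2$ on $[0,T]$.
\end{proof}

\subsection{The averaged system}
\begin{proof}[Proof of Proposition \ref{global}]
Consider any sequence $\e\to0$ and any initial data with $\|v_0^\e\|_V\le R$.

\emph{Step 1: passage to the limit.} Let $u^\e=v^\e-\e^{-1}\alpha\xi-\alpha\xi^1$. On compact subsets of $\Omega$, $u^\e=v_s+\alpha^2\bar u+w^\e+O(\e)$ in $C^1$. The vorticity $\omega^\e=\curl v^\e=\curl u^\e$ solves $\partial_t\omega^\e+\dv(v^\e\omega^\e)=\nu\Delta\omega^\e$. For $\varphi\in C_c^\infty(\Omega)$, test this equation with $\varphi^\e=\varphi-\e\alpha X\cdot\nabla\varphi$. The terms of order $\e^{-1}$ cancel, and we get
\begin{equation}\label{vort}
\frac d{dt}\int\omega^\e\varphi^\e=\int\omega^\e\Big[-\alpha^2\xi\cdot\nabla(X\cdot\nabla\varphi)-\e\alpha'X\cdot\nabla\varphi+(\alpha\xi^1+u^\e)\cdot\nabla\varphi^\e+\nu\Delta\varphi^\e\Big].
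\end{equation}
By Lemma \ref{unif}, the right side is bounded in $L^2(0,T)$. Hence $t\mapsto\int w^\e\cdot\np\varphi$ is uniformly within $O(\e)$ of a bounded sequence in $H^1(0,T)$. The fields $\np\varphi$ are dense in $H$. So, along a subsequence, $w^\e(t)\rightharpoonup w(t)$ in $H$ for every $t$, and $w^\e\rightharpoonup w$ in $L^2(0,T;V)$. Since $V\subset H$ is compact, $w^\e\to w$ strongly in $L^2(Q_T)$.

Put $u=v_s+\alpha^2\bar u+w$. If $g(x,t,\tau)$ is smooth and compactly supported in $x$, this strong convergence gives
\[
\int_{Q_T}\omega^\e g=-\int_{Q_T}u^\e\cdot\np g\longrightarrow\int_{Q_T}(\curl u)\langle g\rangle.
\]
The product $\omega^\e u^\e$ passes to the limit by weak--strong convergence. By \eqref{stokes} and $\langle\xi^1\rangle=0$, the limit of \eqref{vort} is the weak form of
\begin{equation}\label{CL}
\partial_tu+(\curl u)(u+\alpha^2u_S)^\perp-\nu\Delta u+\nabla p=0.
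\end{equation}
Moreover $w\in L^\infty(0,T;H)\cap L^2(0,T;V)$ and $\|w(0)\|\le C_0R$. As for the two dimensional Navier--Stokes equations, $\partial_tw\in L^2(0,T;V')$, so \eqref{CL} can be tested with $w$.

\emph{Step 2: decay for the averaged system.} Write
\[
u+\alpha^2u_S=w+(1-\alpha^2)v_s+\alpha^2b,\qquad b=v_s+u_S+\bar u.
\]
By \eqref{cancel} and (b), $\dG|b|\le C_0\kappa$. We have $w^\perp\cdot w=0$, and both $\Delta v_s$ and $(\curl v_s)v_s^\perp$ are gradients. Therefore
\begin{align*}
\frac12\frac d{dt}\|w\|^2+\nu\|\nabla w\|^2={}&-(1-\alpha^2)\int\curl(w+\alpha^2\bar u)\,v_s^\perp\cdot w-\alpha^2\int(\curl u)\,b^\perp\cdot w\\
&-(\alpha^2)'\int\bar u\cdot w-\nu\alpha^2\int\nabla\bar u:\nabla w.
\end{align*}
By Hardy's inequality, the right side is at most
\[
C_0(1-\alpha^2)\|w\|\|\nabla w\|+C_0\kappa(1+\|\nabla w\|)\|\nabla w\|.
\]
For small $\kappa$ we deduce
\[
\frac d{dt}\|w\|^2+\nu\|\nabla w\|^2\le C_0(1-\alpha^2)\|w\|^2+C_0\kappa^2.
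\]
Since $\int_0^T(1-\alpha^2)\le3$, the Poincar\'e and Gronwall inequalities give
\[
\|w(t)\|^2\le C_0\big(e^{-t/C_0}R^2+\kappa^2\big),\qquad0\le t\le T.
\]

\emph{Step 3: choice of the parameters.} The constant $C_0$ does not depend on $\kappa$ or $T$. Fix $\kappa$ small and $T$ large so that the last bound is at most $\eta/2$ on $[T-1,T]$. On this interval the control vanishes and $w^\e=v^\e-v_s$. If the conclusion of the proposition failed for a sequence $\e\to0$, the strong convergence in Step 1 would give $\int_{T-1}^T\|w\|^2\ge\eta$, a contradiction. So every sufficiently small $\e$ provides the required signal.
\end{proof}

\section{Stabilization of the two dimensional Navier--Stokes equations}\label{fin}
Let $\delta$ be given by Proposition \ref{local}.

\begin{lem}\label{block}
For every $R>0$ there is a signal, on some interval $[0,T]$ with $T\ge3$, such that $\|y(T)\|_V\le\delta$ for every solution with admissible datum and $\|v_0\|_V\le R$. Its values lie in a finite dimensional space independent of $R$.
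\end{lem}
\begin{proof}
Let $R_0$ and $\eta$ be given by Lemma \ref{free}. Let $u_1$, on $[0,T_1]$, be the signal of Proposition \ref{global} for $R_0$ and $\eta/2$. We claim that there is $\delta_2>0$ such that, with this signal,
\[
\|v_0\|_V\le R_0\ \text{ and }\ \|\rho_0\|_{L^1}\le\delta_2\quad\Longrightarrow\quad\int_{T_1-1}^{T_1}\|y\|^2\le\eta
\]
for all admissible data. Otherwise take counterexamples with $\|\rho_{0,k}\|_{L^1}\to0$. Their velocities are bounded in $V^{2,1}(Q_{T_1})$ by Lemma \ref{cauchy}(i), and $\sigma_k\to0$ in $L^2(Q_{T_1})$ by \eqref{mono}. A subsequence converges weakly in $V^{2,1}(Q_{T_1})$ and strongly in $L^2(0,T_1;H^1)$. Its limit is a solution with $\rho\equiv1$ and $\|v_0\|_V\le R_0$, which contradicts Proposition \ref{global}.

Now apply three controls in succession.
\begin{enumerate}
\item The signal of Proposition \ref{flush} achieves $\|\sigma\|_{L^1}\le\delta_2$. By \eqref{mono} this bound persists. By Lemma \ref{cauchy}(i), the velocity at the end of this stage is bounded in $H^1$ in terms of $R$.
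\item The zero control, for a time depending on $R$, achieves $\|y\|_V\le R_0$ by Lemma \ref{free}(i).
\item The signal $u_1$ achieves $\|y\|_V\le\delta$, by the claim and Lemma \ref{free}(ii).
\end{enumerate}
Only $g_0$ and the profiles of $u_1$ are used, and they do not depend on $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We build $u_*$ and the times $t_k$ by induction. Suppose $u_*$ is defined on $[0,t_{k-1}]$. By Lemma \ref{cauchy}(i), there is $R_k$ such that all solutions driven by $u_*$, with admissible datum and $\|v_0\|_V\le k$, satisfy $\|y(t_{k-1})\|_V\le R_k$. Append the signal of Lemma \ref{block} for $R_k$, and let $t_k$ be its final time. This defines a law \eqref{law} with finite dimensional range.

Let $\|v_0\|_V\le R$ and let $k\ge R$ be a positive integer. By construction $t_*\le t_k$. Solutions exist up to $t_*$ and are bounded there in terms of $R$, by Lemma \ref{cauchy}(i). From $t_*$ on, Proposition \ref{local} applies. Hence all maximal solutions are global.

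If $\|v_0\|_V\le\delta$, then $t_*=0$ and \eqref{mainv} is Proposition \ref{local}. Otherwise
\[
\|e^{\beta t}y\|_{V^{2,1}(Q_\infty)}\le C(R)\le C(R)\,\delta^{-1}\|v_0\|_V.
\]
Finally, \eqref{mainv} bounds $\int_0^\infty\|y\|_{H^2}\,dt$ in terms of $R$. So \eqref{mainrho} follows from the upper bound in Theorem \ref{sharp}.
\end{proof}

\section{Further comments}\label{com}
(i) \textbf{The control law.} The law \eqref{law} is a fixed signal followed by one switch to a linear feedback. For small $v_0$ it is the feedback alone, whatever the admissible density. We do not construct a continuous, time independent global feedback. Before the switch the control may be very large, and fluid may leave through part of $\Gamma_c$, as \eqref{sys} allows. The compactness arguments give no explicit bound on the size of the control or on the number of profiles.

(ii) \textbf{The class of solutions.} We do not prove uniqueness for bounded densities with inflow. It is not needed, since all our estimates hold for every solution. Vacuum is not covered, because the bound $\rho\ge m>0$ is used in \eqref{high} and \eqref{darcy}.

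(iii) \textbf{Small time.} The time in Proposition \ref{global} is not small. We make no claim about J.-L.~Lions' problem of small-time global controllability with no-slip walls, discussed in \cite{CMS,CMSZ}.

\end{document}
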